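\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sa}{\mathrm{sa}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\co}{co}
\renewcommand{\subset}{\subseteq}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[A multilinear Grothendieck inequality]{A multilinear Grothendieck inequality for $C^*$-algebras and norm-attainment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every bounded homogeneous polynomial $P$ of degree $N\geq2$ on a $C^*$-algebra admits a state $\varphi$ such that $|P(x)|\leq \kappa N^4\|P\|\|x\|^{N-2}\varphi(x^*x+xx^*)$, where $\kappa$ is an absolute constant. A corresponding inequality holds for all bounded multilinear forms. This extends the theorem of Grothendieck, Pisier and Haagerup from degree two to every degree. The proof rests on a Markov inequality for random contractions, which also gives a linear variational principle for polynomials on unital $C^*$-algebras. Combining the two results, we show that the norm-attaining homogeneous polynomials of each degree are dense on every real space $C_0(L)$. We also show that norm-attaining multilinear forms, homogeneous polynomials and uniformly continuous holomorphic functions are dense on every unital $C^*$-algebra. In particular, the polynomial Bishop--Phelps theorem holds on every real or complex space $C(K)$.
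\end{abstract}

\maketitle

\section{Introduction}

Given a real or complex Banach space $X$, we write $B_X$, $S_X$ and $X^*$ for its closed unit ball, its unit sphere and its dual. A bounded $N$-linear form $T$ on $X_1\times\cdots\times X_N$ \emph{attains its norm} if $|T(x_1,\dots,x_N)|=\|T\|$ for some $x_j\in B_{X_j}$. A polynomial $P$ on $X$ attains its norm if $|P|$ has a maximum on $B_X$. Forms and $N$-homogeneous polynomials are the functionals on the projective tensor products $\widehat\otimes_{\pi,j=1}^NX_j$ and $\widehat\otimes_{\pi,s,N}X$. Thus, to ask whether the norm-attaining ones are dense is to ask for a Bishop--Phelps theorem in which the norm is attained at an elementary tensor.

The answer is positive on spaces with the Radon--Nikod\'ym property (RNP) \cite{AFW,CK}. It is negative in general \cite{AAP}, already for bilinear forms on $L_1[0,1]$ \cite{Choi}, and it may depend on the degree \cite{JP}. Recently, Han, Kim, Mart\'in and Rueda Zoca \cite{HKMR} studied optimal representations in projective tensor products, with the aim of reducing structural hypotheses such as the RNP and the approximation property (AP). They deduced the density of norm-attaining operators from $X^*$ to $Y^{**}$ when $X$ is II-polyhedral and $X^*$ or $Y^*$ has the AP. On arbitrary spaces, Falc\'o \cite{Falco} has proved the density of the homogeneous polynomials whose extensions to the bidual attain their norms.

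Spaces of continuous functions and, more generally, $C^*$-algebras are a natural test for what remains without such hypotheses. In infinite dimension they fail the RNP, and they may fail the AP \cite{Sza}. Alaminos, Choi, Kim and Pay\'a \cite{ACKP} proved density for bilinear forms on $C_0(L)$; see \cite{KLM} for a quantitative version in the complex case, and \cite{Thesis} for a study of these questions on $C^*$-algebras. For polynomials of arbitrary degree on $C(K)$, the density results known to us require $K$ to be scattered \cite{CGKM}.

Degree two is special here because the projective norm is understood. For a state $\varphi$ on a $C^*$-algebra, put
$$\|x\|_\varphi\coloneqq\varphi(x^*x+xx^*)^{1/2}.$$
Grothendieck's theorem, in the noncommutative form due to Pisier \cite{Pis78} and Haagerup \cite{Haa}, says that every bounded bilinear form on two $C^*$-algebras satisfies $|T(x,y)|\leq C\|T\|\|x\|_{\varphi_1}\|y\|_{\varphi_2}$ for suitable states. The same statement with three states is false for trilinear forms, and other trilinear versions fail as well; see \cite{PWPVJ} and the survey \cite{Pis12}. The closest positive results are the commutative inequalities of Blei \cite{Blei79,Blei14} and Tonge \cite{Tonge}, which concern sums of the type $\sum_i f^1_i\otimes\cdots\otimes f^N_i$ and do not provide a dominating measure. An inequality of a different kind, designed for Hochschild cohomology, appears in \cite{CPSS}.

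Our main result, Theorem~\ref{thm:GT}, is that domination by states does hold in every degree. For each bounded $N$-linear form $T$ on arbitrary $C^*$-algebras, $N\geq2$, there are states $\varphi_1,\dots,\varphi_N$ such that
\begin{equation}\label{eq:GT}
|T(x_1,\dots,x_N)|\leq \kappa N^4\|T\|\max_{j<k}\Big(\|x_j\|_{\varphi_j}\|x_k\|_{\varphi_k}\prod_{l\neq j,k}\|x_l\|\Big)
\end{equation}
for all $x_1,\dots,x_N$, where $\kappa$ is an absolute constant. For $N=2$ this is the Pisier--Haagerup theorem, up to the constant; the proof does not use that theorem. For $N\geq3$ it is, to our knowledge, new even for commutative algebras, where it contains the Blei--Tonge inequality (Corollary~\ref{cor:tensor}). No pair can be removed from the maximum, and $T$ cannot in general be split into a sum with one term for each pair (Examples~\ref{ex:pair} and~\ref{ex:split}).

The paper is organized as follows. Section~\ref{sec:markov} contains the main tool: the mean of a polynomial over a random contraction $g$ differs from its value at the unit by at most a multiple of $\|1-\E g\|$ (Theorem~\ref{thm:markov}). Its first step adapts an argument of Anshu, Ben-David and Kundu \cite{ABK} from query complexity. In Section~\ref{sec:GT} we deduce \eqref{eq:GT}, together with its versions for polynomials, projective norms and bounded holomorphic functions.

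The last two sections return to norm-attainment. In Section~\ref{sec:complex} we prove a variational principle with linear perturbations (Theorem~\ref{thm:var}). We also obtain the density of norm-attaining forms, polynomials and holomorphic functions on unital $C^*$-algebras (Theorem~\ref{thm:complex}); for forms and homogeneous polynomials a short Banach algebra argument is enough. Real polynomials are harder, because they need not approach their norm at extreme points. In Section~\ref{sec:real} we use both \eqref{eq:GT} and the variational principle to prove density on every real $C_0(L)$ (Theorem~\ref{thm:real}). We make no density claim for non-unital complex algebras or for real multilinear forms.

\subsection{Notation and classical tools}
All $C^*$-algebras are complex and non-zero. We write $A_\sa$ for the self-adjoint part of $A$, and $\re x=(x+x^*)/2$. All polynomials are continuous, and all measures on compact spaces are Radon. A \emph{real polynomial} on a Banach space $X$ is a real-valued polynomial, not necessarily homogeneous, on the underlying real space. Those of degree at most $d$, $d\geq1$, form a Banach space $\mathcal R_d(X)$ under the norm $\|F\|=\sup_{B_X}|F|$. \emph{Random elements take only finitely many values}, so every expectation is a finite convex combination.

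We use two inequalities in one variable. By Markov's inequality \cite[Theorem 5.1.8]{BE}, a polynomial $p$ of degree at most $n$ satisfies $|p'(0)|\leq 2n^2\max_{[0,1]}|p|$. By Bernstein's inequality \cite[Theorem 11.1.2]{Boas}, an entire function $\theta$ of exponential type at most $\sigma$ with $|\theta|\leq1$ on $\R$ satisfies $|\theta^{(n)}(0)|\leq\sigma^n$ for every $n$. The Hahn--Banach theorem is used in the following form.

\begin{lemma}\label{lem:HB}
Let $X$ be a real normed space, let $c>0$, and let $D\subset X\times\R$ be non-empty. If $t\leq c\|x\|$ for every $(x,t)\in\co(D)$, then there is $\ell\in X^*$ with $\|\ell\|\leq c$ such that $t\leq\ell(x)$ for every $(x,t)\in D$.
\end{lemma}

\begin{proof}
The set $\co(D)$ misses the open convex cone $\{(x,t)\colon t>c\|x\|\}$. Hence some functional $(x,t)\mapsto\beta t-\ell(x)$ is strictly positive on the cone and non-positive on $D$. The cone contains $(0,1)$, so we may take $\beta=1$. Positivity on the cone then gives $\|\ell\|\leq c$.
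\end{proof}

\section{A Markov inequality for random contractions}\label{sec:markov}

Let $A$ be a unital $C^*$-algebra. Each random element $g$ of $B_A$ defines a contraction $M_g$ on $\mathcal R_d(A)$ by
$$(M_gF)(x)\coloneqq\E F(xg).$$
This section is devoted to the following estimate. The letter $\kappa$ will always denote its constant.

\begin{theorem}\label{thm:markov}
There is an absolute constant $\kappa$ such that, for every unital $C^*$-algebra $A$, every $d\geq1$ and every random element $g$ of $B_A$,
$$\|M_g-I\|\leq\kappa d^4\|1-\E g\|.$$
In particular, $|\E F(g)-F(1)|\leq\kappa d^4\|F\|\|1-\E g\|$ for every $F\in\mathcal R_d(A)$.
\end{theorem}

Note that the expectation is inside the norm. Every value of $g$ may be at distance $2$ from the unit while $\|1-\E g\|$ is arbitrarily small.

We begin with positive contractions. In \cite{ABK}, the fractional block sensitivity of a Boolean function is bounded by composing an approximating polynomial with a polynomial of Chebyshev type. The next proof carries that idea over to the functional calculus.

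\begin{lemma}\label{lem:positive}
Let $A$ be a unital $C^*$-algebra, and let $G\in\mathcal R_d(A_\sa)$ satisfy $|G(a)|\leq1$ whenever $0\leq a\leq1$. Then every random element $v$ with $0\leq v\leq1$ satisfies
$$|\E G(v)-G(0)|\leq5d^2\|\E v\|.$$
\end{lemma}

\begin{proof}
By continuity, we may assume that the probabilities are rational. Then $v$ is uniformly distributed on a list $v_1,\dots,v_m$, and $m$ can be made arbitrarily large by repeating the list. Let $n$ be the least positive integer with $n^2\geq\frac{\pi^2}{4}m\|\E v\|$. Put $q(t)=\frac12\big(1-T_n(1-2t)\big)$, where $T_n$ is the Chebyshev polynomial of degree $n$. Then $q(\sin^2\theta)=\sin^2(n\theta)$, so $q(0)=0$ and $q([0,1])\subset[0,1]$. The elements
$$a_i\coloneqq\sin^2\Big(\frac1n\arcsin\sqrt{v_i}\Big)$$
satisfy $q(a_i)=v_i$ and $0\leq a_i\leq\frac{\pi^2}{4n^2}v_i$. By the choice of $n$, we have $\sum_ia_i\leq1$. Therefore
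$$H(y)\coloneqq G\Big(q\Big(\sum_{i=1}^my_ia_i\Big)\Big)\qquad(y\in\R^m)$$
is a polynomial of degree at most $dn$ with $|H|\leq1$ on $\{0,1\}^m$. Its value at $0$ is $G(0)$, and its value at the $i$-th unit vector is $G(v_i)$.

Consider the mean of $H$ over independent Bernoulli variables of parameter $t$:
$$p(t)\coloneqq\sum_{y\in\{0,1\}^m}t^{|y|}(1-t)^{m-|y|}H(y),\qquad |y|=\sum_iy_i.$$
A monomial involving exactly $k$ variables has mean $t^k$. Hence $p$ has degree at most $dn$. Moreover, $|p|\leq1$ on $[0,1]$ and $p'(0)=\sum_i(G(v_i)-G(0))$. Markov's inequality gives
$$|\E G(v)-G(0)|=\frac{|p'(0)|}{m}\leq\frac{2d^2n^2}{m}.$$
As $m\to\infty$, the right-hand side tends to $\frac{\pi^2}{2}d^2\|\E v\|$.
\end{proof}

From this we obtain a rough form of the theorem.

\begin{lemma}\label{lem:rough}
Let $A$ be a unital $C^*$-algebra, let $F\in\mathcal R_d(A)$ with $\|F\|\leq1$, and let $g$ be a random element of $B_A$. Then, with $C_0=3240$,
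$$|\E F(g)-F(1)|\leq\tfrac18+C_0d^2\|1-\E g\|^{1/2}.$$
\end{lemma}

\begin{proof}
Suppose first that $g=e^{ih}$, where $h$ is a random element of $A_\sa$ with $\|h\|\leq\pi$.

Let $a\in A_\sa$ with $\|a\|\leq\pi$. Inserting the exponential series into the real multilinear forms which define $F$, we get
$$F(e^{ita})=\sum_{n=0}^\infty H_n(a)t^n\qquad(t\in\R),$$
where each $H_n$ is a real $n$-homogeneous polynomial on $A_\sa$. The same expansion bounds $\sum_n|H_n(a)||t|^n$ by a constant multiple of $e^{\pi d|t|}$. The series thus defines an entire function of exponential type at most $\pi d$, which is bounded by $1$ on $\R$. Bernstein's inequality yields
$$|H_n(a)|\leq\frac{(\pi d)^n}{n!}\leq\Big(\frac{e\pi d}{n}\Big)^n\leq2^{-n}\qquad(n>18d).$$
Consequently, $H\coloneqq\sum_{n\leq18d}H_n$ satisfies $H(0)=F(1)$ and $|H(a)-F(e^{ia})|\leq\frac18$ whenever $\|a\|\leq\pi$.

We apply Lemma~\ref{lem:positive} in $A\oplus A$ to
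$$G(a_1,a_2)=\tfrac12H\big(\pi(a_1-a_2)\big)\qquad\text{and}\qquad v=\tfrac1\pi(h_+,h_-),$$
where $h_\pm$ are the positive and negative parts of $h$. Since $t^2/\pi^2\leq1-\cos t$ on $[-\pi,\pi]$, every state $\omega$ on $A$ satisfies
$$\E\,\omega(h_\pm/\pi)\leq\big(\E\,\omega(h^2/\pi^2)\big)^{1/2}\leq\omega(1-\re\E g)^{1/2}\leq\|1-\E g\|^{1/2}.$$
Hence $\|\E v\|\leq\|1-\E g\|^{1/2}$, and so $|\E H(h)-H(0)|\leq10(18d)^2\|1-\E g\|^{1/2}$. This proves the lemma for exponentials.

For general $g$, take an independent uniform sign $\varepsilon$ and form the Halmos dilation
$$U\coloneqq\begin{pmatrix}g&-\varepsilon(1-gg^*)^{1/2}\\ \varepsilon(1-g^*g)^{1/2}&g^*\end{pmatrix},$$
which is a random unitary of $M_2(A)$. Given $0<c<1$ and a further independent uniform sign $\varepsilon'$, put
$$W\coloneqq\begin{pmatrix}cU&-\varepsilon'\sqrt{1-c^2}\\ \varepsilon'\sqrt{1-c^2}&cU^*\end{pmatrix}\in M_4(A).$$
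Then $W$ is unitary and $\|\re W\|\leq c$. Thus $-1$ is not in its spectrum, and $W=e^{ih}$ with $h=h^*$ and $\|h\|\leq\pi$. The matrix $\E W$ is diagonal, with entries $c\,\E g$ or $c\,\E g^*$, so $\|1-\E W\|=\|1-c\,\E g\|$. The first case, applied to the polynomial $(y_{jk})\mapsto F(y_{11})$ on $M_4(A)$, gives
$$|\E F(cg)-F(1)|\leq\tfrac18+C_0d^2\|1-c\,\E g\|^{1/2}.$$
It remains to let $c\to1$.
\end{proof}

Both the additive term and the square root disappear when the lemma is applied to a whole random walk. The argument is a discrete form of the usual proof that a norm-continuous semigroup has a bounded generator.

\begin{proof}[Proof of Theorem~\ref{thm:markov}]
Fix $\alpha>\|1-\E g\|$. If $g_1,\dots,g_k$ are independent copies of $g$, then $M_g^k=M_{g_1\cdots g_k}$ and
$$\|1-\E(g_1\cdots g_k)\|=\|1-(\E g)^k\|\leq k\alpha.$$
For $x\in B_A$ and $F\in\mathcal R_d(A)$, the polynomial $y\mapsto F(xy)$ has norm at most $\|F\|$. Applying Lemma~\ref{lem:rough} to these polynomials, we obtain
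$$\|M_g^k-I\|\leq\tfrac18+C_0d^2\sqrt{k\alpha}.$$
Let $n$ be the integer part of $(16C_0^2d^4\alpha)^{-1}$. The last bound is smaller than $\frac12$ for $0\leq k\leq n$. Hence $V\coloneqq\frac1{n+1}\sum_{k=0}^nM_g^k$ is invertible, with $\|V^{-1}\|\leq2$. Since
$$V(I-M_g)=\frac{I-M_g^{n+1}}{n+1},$$
we conclude that $\|I-M_g\|\leq4/(n+1)\leq64C_0^2d^4\alpha$. The theorem follows with $\kappa=64C_0^2$.
\end{proof}

\begin{rem}
We have not determined the best power of $d$. It is at least $2$, as is seen by taking $A=\mathbb C$, $F(x)=T_d(\re x)$ and a real constant $g$ close to $1$.
\end{rem}

\section{Grothendieck's inequality in every degree}\label{sec:GT}

We now state the main result of the paper.

\begin{theorem}\label{thm:GT}
Let $N\geq2$, and let $A,A_1,\dots,A_N$ be $C^*$-algebras.
\begin{itemize}
\item[(1)] For every $N$-homogeneous polynomial $P\colon A\to\mathbb C$, there is a state $\varphi$ on $A$ such that
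$$|P(x)|\leq\kappa N^4\|P\|\,\|x\|^{N-2}\|x\|_\varphi^2\qquad\forall x\in A.$$
\item[(2)] For every bounded $N$-linear form $T$ on $A_1\times\cdots\times A_N$, there are states $\varphi_j$ on $A_j$ such that \eqref{eq:GT} holds for all $x_j\in A_j$.
\end{itemize}
\end{theorem}

To prove it, we move Theorem~\ref{thm:markov} from the unit to the origin.

\begin{prop}\label{prop:origin}
Let $A$ be a $C^*$-algebra, let $F\in\mathcal R_d(A)$, and let $x$ be a random element of $B_A$. Then
$$|\E F(x)-F(0)|\leq\kappa d^4\|F\|\big(\|\E x\|+\|\E(x^*x+xx^*)\|\big).$$
\end{prop}

\begin{proof}
Assume first that $A$ is unital, and consider the random unitary
$$g\coloneqq\begin{pmatrix}(1-xx^*)^{1/2}&x\\-x^*&(1-x^*x)^{1/2}\end{pmatrix}\in M_2(A).$$
Since $0\leq1-\sqrt{1-t}\leq t$ on $[0,1]$, the diagonal part of $1-\E g$ has norm at most $\|\E(x^*x+xx^*)\|$. The off-diagonal part has norm $\|\E x\|$. Now apply Theorem~\ref{thm:markov} to $(y_{jk})\mapsto F(y_{12})$.

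If $A$ has no unit, let $(e_\lambda)$ be a contractive approximate unit. The polynomials $y\mapsto F(e_\lambda y)$ on the unitization have norm at most $\|F\|$ and converge to $F$ pointwise on $A$. The inequality passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GT}]
(1) We may assume that $P\neq0$. Put $c=\kappa N^4\|P\|$, and let $x$ be a random element of $B_A$. For each value of $x$, choose a unimodular scalar $\zeta$ with $P(\zeta x)=|P(x)|$. Let $\omega$ be an independent uniformly distributed $N$-th root of unity, and put $y=\omega\zeta x$. Then $\E y=0$ because $N\geq2$. Also, $P(y)=|P(x)|$, $y^*y=x^*x$ and $yy^*=xx^*$. Proposition~\ref{prop:origin}, applied to $\re P$ and $y$, gives
\begin{equation}\label{eq:summing}
\E|P(x)|\leq c\,\|\E(x^*x+xx^*)\|.
\end{equation}
This is the hypothesis of Lemma~\ref{lem:HB} for the set
$$D=\{(x^*x+xx^*,|P(x)|)\colon x\in B_A\}\subset A_\sa\times\R.$$
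We obtain a hermitian functional $\ell$ with $\|\ell\|\leq c$ and $|P(x)|\leq\ell(x^*x+xx^*)$ on $B_A$. By the Jordan decomposition, $\ell\leq c\varphi$ for some state $\varphi$. Thus $|P(x)|\leq c\|x\|_\varphi^2$ on $B_A$, and (1) follows by homogeneity.

(2) Regard $T$ as an $N$-homogeneous polynomial, of the same norm, on the $C^*$-algebra $A_1\oplus\cdots\oplus A_N$. A state on this algebra is a convex combination of states $\varphi_j$ on the summands. Hence (1) gives, with $c=\kappa N^4\|T\|$,
$$|T(x_1,\dots,x_N)|\leq c\max_j\|x_j\|_{\varphi_j}^2\qquad(x_j\in B_{A_j}).$$
Let the $x_j$ be unit vectors and put $a_j=\|x_j\|_{\varphi_j}$. After relabelling, assume that $a_1\geq a_2\geq\cdots\geq a_N$. Replacing $x_1$ by $tx_1$, where $0<t\leq1$, we get
$$t\,|T(x_1,\dots,x_N)|\leq c\max\{t^2a_1^2,a_2^2\}.$$
Take $t=a_2/a_1$ if $a_2>0$, and let $t\to0$ otherwise. In both cases $|T(x_1,\dots,x_N)|\leq ca_1a_2$. This is \eqref{eq:GT} for unit vectors, and the general case follows by homogeneity in each variable.
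\end{proof}

In terms of the projective norm, the result reads as follows.

\begin{cor}\label{cor:tensor}
Let $N\geq2$.
\begin{itemize}
\item[(1)] If $A_1,\dots,A_N$ are $C^*$-algebras, $x_{i,j}\in B_{A_j}$ and $\lambda_i\geq0$ for $1\leq i\leq m$, then
$$\Big\|\sum_{i}\lambda_i\,x_{i,1}\otimes\cdots\otimes x_{i,N}\Big\|_\pi\leq\kappa N^4\max_j\Big\|\sum_i\lambda_i\big(x_{i,j}^*x_{i,j}+x_{i,j}x_{i,j}^*\big)\Big\|.$$
\item[(2)] Let $T$ be an $N$-linear form on complex $\ell_\infty^n$, and let $\lambda$ be a positive measure on any measurable space. If the functions $f^j_s$ belong to the unit balls of both $L_2(\lambda)$ and $L_\infty(\lambda)$, then
$$\Big|\sum_{s_1,\dots,s_N=1}^nT(e_{s_1},\dots,e_{s_N})\int f^1_{s_1}\cdots f^N_{s_N}\,d\lambda\Big|\leq2\kappa N^4\|T\|.$$
\end{itemize}
\end{cor}

\begin{proof}
For (1), normalize so that $\sum_i\lambda_i=1$, and apply \eqref{eq:summing} to all norm-one forms, viewed as polynomials on $A_1\oplus\cdots\oplus A_N$. For (2), dominated convergence reduces the matter to simple functions. These are constant on disjoint sets $E_1,\dots,E_m$ of finite measure and vanish elsewhere. Apply (1) with $\lambda_i=\lambda(E_i)$ and $x_{i,j}=(f^j_s|_{E_i})_s\in\ell_\infty^n$.
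\end{proof}

When $\lambda$ is a counting measure, the $L_\infty$ condition is automatic, and (2) is the inequality of Blei \cite{Blei79} and Tonge \cite{Tonge}. Since our constant grows only polynomially with the degree, we can also sum Taylor series.

\begin{cor}
Let $f$ be a bounded holomorphic function on the open unit ball of a $C^*$-algebra. Then there is a state $\varphi$ such that, with an absolute constant $C$,
$$|f(x)-f(0)-f'(0)x|\leq\frac{C\|f\|_\infty}{(1-\|x\|)^7}\,\|x\|_\varphi^2\qquad(\|x\|<1).$$
\end{cor}

\begin{proof}
The homogeneous terms $P_N$ of $f$ satisfy $\|P_N\|\leq\|f\|_\infty$ by the Cauchy inequalities. For $N\geq2$, let $\varphi_N$ be a state given by Theorem~\ref{thm:GT}(1) for $P_N$, and put $\varphi=\sum_{N\geq2}\frac{\varphi_N}{N(N-1)}$. Then $|P_N(x)|\leq\kappa N^6\|f\|_\infty\|x\|^{N-2}\|x\|_\varphi^2$, and we sum over $N\geq2$.
\end{proof}

The next two examples show that the shape of Theorem~\ref{thm:GT} cannot be improved, even for commutative algebras.

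\begin{example}\label{ex:pair}
{\slshape For $N\geq3$, no pair can be omitted from \eqref{eq:GT}. Moreover, $\|x\|^{N-2}\|x\|_\varphi^2$ cannot be replaced by $\|x\|^{N-p}\|x\|_\varphi^p$ with $p>2$, whatever the constant.}

Consider the norm-one form on $C(\mathbb T)^2\times c_0^{N-2}$ given by
$$T(f,g,a_3,\dots,a_N)=\sum_{n\geq1}\widehat f(n)\widehat g(n)a_3(n)\cdots a_N(n).$$
It equals $1$ at $(z^n,z^n,e_n,\dots,e_n)$, while $\|e_n\|_\varphi\to0$ for every state $\varphi$ on $c_0$. Hence the pair $(1,2)$ is needed. Next, for $0<t\leq1$, the vectors $x_n=(tz^n,tz^n,e_n,\dots,e_n)$ have norm one in the direct sum and $T(x_n)=t^2$. Every state $\varphi$ on the direct sum satisfies $\limsup_n\|x_n\|_\varphi^2\leq2t^2$. Letting $t\to0$ excludes $p>2$.
\end{example}

\begin{example}\label{ex:split}
{\slshape There is no constant $C$ such that every trilinear form $T$ on every $\ell_\infty^m$ is a sum $T_{12}+T_{13}+T_{23}$, where each $T_{jk}$ is bounded by $C\|T\|\|x_j\|_{L_2(\mu)}\|x_k\|_{L_2(\nu)}\|x_l\|$ for some probabilities $\mu,\nu$.} Here $l$ is the remaining index.

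On $\ell_\infty^{n\times n}$, let $T(x,y,w)=\sum_{i,j,k}\varepsilon_{ijk}x_{ij}y_{jk}w_{ki}$. By Hoeffding's inequality and a union bound over the $2^{3n^2}$ triples of sign matrices, the signs $\varepsilon_{ijk}$ can be chosen so that $\|T\|=O(n^{5/2})$; passing to complex scalars costs a factor of at most $8$. The tensor $z=\sum\varepsilon_{ijk}\,e_{ij}\otimes e_{jk}\otimes e_{ki}$ satisfies $T(z)=n^3$. With independent uniform signs $a_i$ and $b_j$, we have
$$z=\E\sum_k\Big(\sum_{i,j}\varepsilon_{ijk}a_ib_je_{ij}\Big)\otimes\Big(\sum_jb_je_{jk}\Big)\otimes\Big(\sum_ia_ie_{ki}\Big).$$
As $k$ varies, the second factors are disjointly supported, and so are the third ones. The Cauchy--Schwarz inequality gives $|T_{23}(z)|\leq C\|T\|$. The other two terms are treated in the same way. Thus $n^3\leq3C\|T\|$, which is false for large $n$.
\end{example}

\section{Unital $C^*$-algebras and norm-attainment}\label{sec:complex}

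Stegall's variational principle \cite{Ste} produces maxima by means of small linear perturbations, but it requires the RNP. Theorem~\ref{thm:markov} gives a substitute for polynomials, in which the point does not even have to move.

\begin{theorem}\label{thm:var}
Let $A$ be a unital $C^*$-algebra, let $F\in\mathcal R_d(A)$ with $\|F\|\leq1$, and let $\eta>0$. Suppose that $u$ is a unitary with $F(u)\geq\sup_{B_A}F-\eta$. Then there is $\phi\in A^*$ with $\|\phi\|\leq\kappa d^4\sqrt{2\eta}$ such that $F+\re\phi$ attains its maximum over $B_A$ at $u$.
\end{theorem}

\begin{proof}
After composing with the surjective isometry $x\mapsto ux$, we may assume that $u=1$. Let $g$ be a random element of $B_A$. Put $\beta=\|M_g-I\|$ and
$$\theta(t)\coloneqq\big(e^{t(M_g-I)}F\big)(1)=e^{-t}\sum_{k=0}^\infty\frac{t^k}{k!}(M_g^kF)(1)\qquad(t\geq0).$$
This is an average of values of $F$ on $B_A$, so $\theta(t)\leq\theta(0)+\eta$. The operators $e^{t(M_g-I)}$ are contractions, so $|\theta''|\leq\beta^2$. Taylor's formula gives $t\theta'(0)\leq\eta+t^2\beta^2/2$ for all $t>0$. Optimizing in $t$ and using Theorem~\ref{thm:markov}, we get
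$$\E F(g)-F(1)=\theta'(0)\leq\beta\sqrt{2\eta}\leq\kappa d^4\sqrt{2\eta}\,\|1-\E g\|.$$
Apply Lemma~\ref{lem:HB} to $\{(1-x,F(x)-F(1))\colon x\in B_A\}$. It provides $\phi\in A^*$, with the required bound, such that $F(x)-F(1)\leq\re\phi(1-x)$ on $B_A$.
\end{proof}

Complex polynomials always approach their norm at unitaries, by an argument of Harris \cite{Har}. Indeed, if $\|x\|<1$, then the map
$$\zeta\longmapsto(1-xx^*)^{-1/2}(\zeta+x)(1+\zeta x^*)^{-1}(1-x^*x)^{1/2}$$
is holomorphic near the closed unit disc, takes unitary values on the circle, and sends $0$ to $x$. By the maximum modulus principle, every complex polynomial $P$ on a unital $C^*$-algebra satisfies
\begin{equation}\label{eq:harris}
\|P\|=\sup\{|P(u)|\colon u\text{ unitary}\}.
\end{equation}

We denote by $\mathcal A_u(B_A)$ the space of uniformly continuous functions on $B_A$ which are holomorphic in the interior, with the supremum norm.

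\begin{theorem}\label{thm:complex}
Let $A,A_1,\dots,A_N$ be unital $C^*$-algebras. The norm-attaining elements are dense in each of the following spaces:
\begin{itemize}
\item[(1)] the bounded $N$-linear forms on $A_1\times\cdots\times A_N$;
\item[(2)] the $N$-homogeneous polynomials on $A$;
\item[(3)] the space $\mathcal A_u(B_A)$.
\end{itemize}
\end{theorem}

In (1) and (2) the perturbation need not be linear, and then Section~\ref{sec:markov} can be avoided. It is enough to know that the norm of a unital Banach algebra is strongly subdifferentiable at the unit. This fact is classical (see \cite{MMPR}), although we have not seen it applied to the present problem. We recall its proof.

\begin{lemma}\label{lem:ssd}
Let $Z$ be a complex Banach algebra with a unit of norm one, and let $0<\eta\leq1$. If $\Phi\in B_{Z^*}$ and $\re\Phi(1)\geq1-\eta$, then there is $\Psi\in Z^*$ with $\Psi(1)=\|\Psi\|=1$ and $\|\Psi-\Phi\|\leq3\sqrt\eta$.
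\end{lemma}

\begin{proof}
Let $\mathcal S=\{\Psi\in B_{Z^*}\colon\Psi(1)=1\}$. For $z\in S_Z$, put $m=\max_{\Psi\in\mathcal S}\re\Psi(z)$. By \cite[Theorem 3.4]{BD}, $\|e^{tz}\|\leq e^{tm}$ for $t\geq0$. For $t=\sqrt\eta$ we obtain
$$1-\eta+t\re\Phi(z)\leq\|1+tz\|\leq e^{tm}+t^2\leq1+tm+2t^2.$$
Thus $\re\Phi(z)\leq m+3\sqrt\eta$. By separation, $\Phi$ belongs to the $w^*$-compact convex set $\mathcal S+3\sqrt\eta\,B_{Z^*}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
(1) Let $\|T\|=1$ and $0<\eta<1$. By \eqref{eq:harris} and a rotation, there are unitaries $u_j$ with $T(u_1,\dots,u_N)\geq1-\eta$. Composing with the isometries $x\mapsto u_jx$, we may assume that $u_j=1$. The space $\widehat\otimes_{\pi,j=1}^NA_j$ is a Banach algebra with norm-one unit $1\otimes\cdots\otimes1$. Lemma~\ref{lem:ssd} gives a form within $3\sqrt\eta$ of $T$ which attains its norm at $(1,\dots,1)$.

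(2) The same argument applies to $\widehat\otimes_{\pi,s,N}A$. Its norm is submultiplicative because $x^{\otimes N}y^{\otimes N}=(xy)^{\otimes N}$.

(3) Polynomials are dense in $\mathcal A_u(B_A)$, so it suffices to approximate a complex polynomial $P$ with $\|P\|=1$. By \eqref{eq:harris} and Theorem~\ref{thm:var} for $F=|P|^2$, there are a unitary $u$ with $\tau\coloneqq|P(u)|^2\geq\frac12$ and a functional $\phi$, of norm as small as we wish, such that
$$|P(x)|^2\leq\tau+\re\phi(u-x)\qquad\forall x\in B_A.$$
Define $f(x)=P(x)\exp\big(\phi(x-u)/(2\tau)\big)$. Writing $s=\re\phi(u-x)/\tau$, we have $|f(x)|^2\leq\tau(1+s)e^{-s}\leq\tau=|f(u)|^2$ on $B_A$. Hence $f\in\mathcal A_u(B_A)$ attains its norm, and $\|f-P\|\leq e^{2\|\phi\|}-1$.
\end{proof}

\begin{rem}~
\begin{itemize}
\item[(1)] {\slshape The norm-attaining operators from $A$ to $B^*$ are dense for all unital $C^*$-algebras $A$ and $B$.} This follows from the case $N=2$. In contrast with the corresponding result of \cite{HKMR}, no approximation property is involved; one may take $A=B=\mathcal L(\ell_2)$.
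\item[(2)] {\slshape For complex $C(K)$, Theorem~\ref{thm:complex}(2) removes the hypothesis that $K$ is scattered from the density theorem of \cite{CGKM}.} As in that theorem, the approximating polynomials attain their norms at extreme points.
\item[(3)] The analogue of Theorem~\ref{thm:complex}(3) for spaces with the RNP is proved in \cite{AAGM}.
\end{itemize}
\end{rem}

\section{Density of norm-attaining polynomials on real $C_0(L)$}\label{sec:real}

In this section, function spaces are real unless stated otherwise. Our goal is the following result.

\begin{theorem}\label{thm:real}
Let $L$ be a locally compact Hausdorff space and let $N\in\mathbb N$. Then the norm-attaining $N$-homogeneous polynomials are dense in the space of all $N$-homogeneous polynomials on $C_0(L)$.
\end{theorem}

We need a real form of Theorem~\ref{thm:GT}(2). Let $K$ be compact, and let $T$ be a bounded $k$-linear form on $C(K)$, $k\geq2$. Its complexification has norm at most $2^k\|T\|$. Averaging the $k$ states given by the theorem, we find a probability $\mu$ on $K$ such that
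\begin{equation}\label{eq:realGT}
|T(v_1,\dots,v_k)|\leq C_k\|T\|\max_{i<j}\Big(\|v_i\|_{L_2(\mu)}\|v_j\|_{L_2(\mu)}\prod_{l\neq i,j}\|v_l\|\Big).
\end{equation}
By a further average, $r$ forms can share one measure, at the cost of a factor $r$.

The plan is to view $B_{C(K)}$ as the set of real parts of the complex unit ball and to apply Theorem~\ref{thm:var}. This leads to a perturbation involving $\sqrt{1-g^2}$, which is badly approximated by quadratic polynomials where the maximizer is close to $\pm1$ without being equal to it. We shall arrange that this region has small measure, and control its contribution by \eqref{eq:realGT}.

\begin{proof}[Proof of Theorem~\ref{thm:real}]
The case $N=1$ is the Bishop--Phelps theorem, so let $N\geq2$. We may assume that $\|P\|=\sup_{B_{C_0(L)}}P=1$. Let $K=L\cup\{\infty\}$ be the one-point compactification, with $\infty$ isolated if $L$ is compact, and put $X=C(K)$. We extend $P$ to a norm-one $N$-homogeneous polynomial on $X$ by $P(g)=\lim_{\mathcal U}P(e_\lambda g)$. Here $(e_\lambda)$ is a contractive approximate unit of $C_0(L)$, and $\mathcal U$ is an ultrafilter refining the order filter.

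The letter $C$ denotes constants which depend only on $N$. For $f\in B_X$, write
$$P(f+v)=P(f)+\int v\,dm_f+\sum_{k=2}^NT_{k,f}(v,\dots,v),$$
where $m_f$ is a signed measure and $T_{k,f}$ is a symmetric $k$-linear form. By polarization, the maps $f\mapsto m_f$ and $f\mapsto T_{k,f}$ are bounded by $C$ and are $C$-Lipschitz on $B_X$. For $r>0$, let $c_r(t)=\max\{-r,\min\{t,r\}\}$.

Fix $0<\gamma\leq\frac12$ and an integer $n\geq\gamma^{-2}$. Define $\delta_0=\gamma$ and $\delta_{i+1}=\delta_i^6$. Choose $f_0\in S_{C_0(L)}$ with $P(f_0)\geq1-\delta_{3n}$. Then choose a probability $\mu$ such that $|m_{f_0}|\leq C\mu$ and \eqref{eq:realGT} holds, with constant $C$, for all the forms $T_{k,f_0}$.

Put $\rho=1-|f_0|$. The $n$ open sets $\{\delta_{3j+3}<\rho<\delta_{3j}\}$, $0\leq j<n$, are disjoint, so one of them has $\mu$-measure at most $\gamma^2$. For that $j$, let $a=\delta_{3j+1}$ and $b=\delta_{3j+2}=a^6$. By Urysohn's lemma, there is $\chi\in X$ with
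$$0\leq\chi\leq1,\qquad\chi=1\text{ on }\{b\leq\rho\leq a\},\qquad\int\chi\,d\mu\leq\gamma^2.$$
The norm will be attained at
$$f\coloneqq c_1\Big(\frac{f_0}{1-b}\Big)\in S_{C_0(L)}.$$
We have $\|f-f_0\|\leq b$, and hence $P(f)\geq1-Cb$. The function $s\coloneqq\sqrt{1-f^2}$ vanishes on $\{\rho\leq b\}$, and $s^2\geq a-b\geq a/2$ on $\{\rho>a\}$.

To each $g\in B_X$ we associate the functions
$$v\coloneqq g-f,\qquad u\coloneqq\chi\,c_\gamma(v),\qquad v'\coloneqq v-u,\qquad g'\coloneqq f+v'.$$
At each point, $g'$ lies between $f$ and $g$, so $g'\in B_X$. Moreover,
\begin{equation}\label{eq:trunc}
|u|\leq\min\{\gamma,\chi|v|\},\qquad|v'|\leq|v|\leq2,\qquad|u-\chi v|=|v'-(1-\chi)v|\leq\gamma^{-1}\chi v^2.
\end{equation}
We call a function $G\colon B_X\to\R$ \emph{small} if there are a signed measure $\lambda$ and a positive measure $\nu$, both of norm at most $C\gamma$, such that
$$G(g)\leq\int v\,d\lambda+\int v^2\,d\nu\qquad\forall g\in B_X.$$
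A sum of at most $C$ small functions is small.

\medskip
\emph{Claim 1}. The function $g\mapsto P(g')-P(f)$ is small.
\medskip

Apply Theorem~\ref{thm:var} in the complex algebra $C(K,\mathbb C)$ to $F(x)=P(\re x)$ and the unitary $f+is$, with $\eta=Cb$. We get real measures $\lambda_0$ and $\nu_0$, of norm at most $C\sqrt b=Ca^3$, such that
$$P(g')+\int g'\,d\lambda_0+\int h\,d\nu_0\leq P(f)+\int f\,d\lambda_0+\int s\,d\nu_0$$
whenever $h\in X$ and $g'^2+h^2\leq1$. Put $s'=\sqrt{1-g'^2}$ and take the supremum over $h=\theta s'$, $\theta\in B_X$. Since $s\geq0$, this gives
\begin{equation}\label{eq:sqrt}
P(g')-P(f)\leq-\int v'\,d\lambda_0+\int(s-s')\,d|\nu_0|.
\end{equation}

Let $\beta=f/s$ on $\{\rho>a\}$ and $\beta=0$ elsewhere, so that $|\beta|\leq(2/a)^{1/2}$. We check that, pointwise on $K$,
\begin{equation}\label{eq:pointwise}
s-s'\leq\beta v'+Ca^{-2}v^2.
\end{equation}
On $\{\rho<b\}$ this holds because $s=0$. On $\{b\leq\rho\leq a\}$ we have $\chi=1$, so $s'=s$ unless $|v|>\gamma$. Hence $s-s'\leq\gamma^{-2}v^2\leq a^{-2}v^2$ there. On $\{\rho>a\}$ we use $s^2-s'^2=(f+g')v'=2fv'+v'^2$. It implies $|s-s'|\leq2|v'|/s$, and therefore
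$$s-s'=\frac{s^2-s'^2}{2s}+\frac{(s-s')^2}{2s}\leq\frac fs\,v'+\frac{3v'^2}{s^3}.$$
As $s^2\geq a/2$ on this set, \eqref{eq:pointwise} follows.

The measure $\lambda_1=\beta|\nu_0|-\lambda_0$ has norm at most $Ca^{5/2}\leq C\gamma^2$. From \eqref{eq:trunc}, \eqref{eq:sqrt} and \eqref{eq:pointwise}, we obtain
$$P(g')-P(f)\leq\int(1-\chi)v\,d\lambda_1+\gamma^{-1}\int v^2\,d|\lambda_1|+Ca^{-2}\int v^2\,d|\nu_0|.$$
Since $a^{-2}\|\nu_0\|\leq Ca\leq C\gamma$, Claim 1 is proved.

\medskip
\emph{Claim 2}. The function $g\mapsto P(g)-P(g')$ is small.
\medskip

Expanding at $f$ and telescoping, we have
$$P(g)-P(g')=\int u\,dm_f+\sum_{k=2}^N\sum_{i=0}^{k-1}T_{k,f}(u,\underbrace{v,\dots,v}_{i},\underbrace{v',\dots,v'}_{k-1-i}).$$
By \eqref{eq:trunc}, the first term is at most $\int\chi v\,dm_f+\gamma^{-1}\int\chi v^2\,d|m_f|$. It is small because
$$\int\chi\,d|m_f|\leq C\int\chi\,d\mu+\|m_f-m_{f_0}\|\leq C\gamma^2.$$

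In each of the other terms, write $T_{k,f}=T_{k,f_0}+(T_{k,f}-T_{k,f_0})$. The difference has norm at most $Cb$. By \eqref{eq:realGT} and \eqref{eq:trunc}, it contributes at most $Cb\int v^2\,d\mu_k$, for a probability $\mu_k$ independent of $g$. This is small. For $T_{k,f_0}$ we use \eqref{eq:realGT} with the measure $\mu$, and distinguish whether or not $u$ belongs to the maximizing pair. The contribution is at most
$$C\Big(\|u\|_{L_2(\mu)}\|v\|_{L_2(\mu)}+\|u\|\,\|v\|_{L_2(\mu)}^2\Big)\leq C\int(\gamma^{-1}\chi+\gamma)v^2\,d\mu.$$
Since $\int(\gamma^{-1}\chi+\gamma)\,d\mu\leq2\gamma$, this proves Claim 2.

\medskip
By the two claims, there are $\varepsilon=C\gamma$ and measures $\lambda,\nu$ with $\|\lambda\|+\|\nu\|\leq\varepsilon$ such that $P(f)\geq1-\varepsilon$ and
\begin{equation}\label{eq:quadratic}
P(g)\leq P(f)+\int v\,d\lambda+\int v^2\,d\nu\qquad\forall g\in B_X.
\end{equation}
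It remains to make the perturbation homogeneous. Choose $\psi\in S_{X^*}$ with $\psi(f)=1$. For $g\in X$, put $z=\psi(g)$ and $w=g-zf$; both depend linearly on $g$. Define the $N$-homogeneous polynomial
$$Q(g)\coloneqq P(g)-z^{N-1}\int w\,d\lambda-z^{N-2}\int w^2\,d\nu+4N\varepsilon z^N.$$
Then $\|Q-P\|\leq4(N+1)\varepsilon$ and $Q(f)=P(f)+4N\varepsilon\geq1+7\varepsilon$.

\medskip
\emph{Claim 3}. The polynomial $Q$ attains its norm at $f$.
\medskip

Let $g\in B_X$. Since $|Q(-g)|=|Q(g)|$, we may assume that $0\leq z\leq1$. We have $\|v\|,\|w\|\leq2$ and $\|w-v\|=1-z$. It follows that
$$\|v-z^{N-1}w\|\leq4N(1-z)\qquad\text{and}\qquad\|v^2-z^{N-2}w^2\|\leq4N(1-z).$$
Together with \eqref{eq:quadratic}, this gives
$$Q(g)\leq P(f)+4N\varepsilon(1-z)+4N\varepsilon z^N\leq Q(f).$$
On the other hand, $Q(g)\geq-1-4\varepsilon\geq-Q(f)$, which proves Claim 3.

\medskip
As $f\in S_{C_0(L)}$, the restriction of $Q$ to $C_0(L)$ attains its norm. Its distance to $P$ is at most $C\gamma$, and $\gamma$ is arbitrarily small.
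\end{proof}

Theorems~\ref{thm:complex}(2) and~\ref{thm:real} together settle the polynomial problem for all compact spaces and both scalar fields.

\begin{cor}
Let $K$ be a compact Hausdorff space and let $N\in\mathbb N$. Every $N$-homogeneous polynomial on the real or complex space $C(K)$ is a norm limit of norm-attaining $N$-homogeneous polynomials.
\end{cor}

\begin{thebibliography}{99}

\bibitem{AAP} M.~D. Acosta, F.~J. Aguirre, and R.~Pay\'a, \emph{There is no bilinear Bishop--Phelps theorem}, Israel J. Math. \textbf{93} (1996), 221--227.

\bibitem{AAGM} M.~D. Acosta, J.~Alaminos, D.~Garc\'ia, and M.~Maestre, \emph{On holomorphic functions attaining their norms}, J. Math. Anal. Appl. \textbf{297} (2004), 625--644.

\bibitem{ACKP} J.~Alaminos, Y.~S. Choi, S.~G. Kim, and R.~Pay\'a, \emph{Norm attaining bilinear forms on spaces of continuous functions}, Glasgow Math. J. \textbf{40} (1998), 359--365.

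\bibitem{ABK} A.~Anshu, S.~Ben-David, and S.~Kundu, \emph{On query-to-communication lifting for adversary bounds}, arXiv:2012.03415.

\bibitem{AFW} R.~M. Aron, C.~Finet, and E.~Werner, \emph{Some remarks on norm-attaining $n$-linear forms}, in: Function Spaces (Edwardsville, 1994), Dekker, 1995, 19--28.

\bibitem{Blei79} R.~C. Blei, \emph{Multidimensional extensions of the Grothendieck inequality and applications}, Ark. Mat. \textbf{17} (1979), 51--68.

\bibitem{Blei14} R.~C. Blei, \emph{The Grothendieck inequality revisited}, Mem. Amer. Math. Soc. \textbf{232} (2014); arXiv:1111.7304.

\bibitem{Boas} R.~P. Boas, \emph{Entire Functions}, Academic Press, 1954.

\bibitem{BD} F.~F. Bonsall and J.~Duncan, \emph{Numerical Ranges of Operators on Normed Spaces and of Elements of Normed Algebras}, Cambridge University Press, 1971.

\bibitem{BE} P.~Borwein and T.~Erd\'elyi, \emph{Polynomials and Polynomial Inequalities}, Springer, 1995.

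\bibitem{Choi} Y.~S. Choi, \emph{Norm attaining bilinear forms on $L^1[0,1]$}, J. Math. Anal. Appl. \textbf{211} (1997), 295--300.

\bibitem{CGKM} Y.~S. Choi, D.~Garc\'ia, S.~G. Kim, and M.~Maestre, \emph{Norm or numerical radius attaining polynomials on $C(K)$}, J. Math. Anal. Appl. \textbf{295} (2004), 80--96.

\bibitem{CK} Y.~S. Choi and S.~G. Kim, \emph{Norm or numerical radius attaining multilinear mappings and polynomials}, J. London Math. Soc. (2) \textbf{54} (1996), 135--147.

\bibitem{CPSS} E.~Christensen, F.~Pop, A.~M. Sinclair, and R.~R. Smith, \emph{Hochschild cohomology of factors with property $\Gamma$}, Ann. of Math. (2) \textbf{158} (2003), 635--659.

\bibitem{Falco} J.~Falc\'o, \emph{Density of polynomials whose Aron--Berner extensions attain their norms}, arXiv:2610.18117.

\bibitem{Thesis} \emph{Formas multilineales en $C^*$-\'algebras}, Chapter 3 of a doctoral thesis, Universidad de Granada, \url{https://digibug.ugr.es/handle/10481/4550}.

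\bibitem{Haa} U.~Haagerup, \emph{The Grothendieck inequality for bilinear forms on $C^*$-algebras}, Adv. Math. \textbf{56} (1985), 93--116.

\bibitem{HKMR} M.~Han, S.~K. Kim, M.~Mart\'in, and A.~Rueda Zoca, \emph{Projective norm-attainments and their implications}, arXiv:2607.28054.

\bibitem{Har} L.~A. Harris, \emph{Banach algebras with involution and M\"obius transformations}, J. Funct. Anal. \textbf{11} (1972), 1--16.

\bibitem{JP} M.~Jim\'enez Sevilla and R.~Pay\'a, \emph{Norm attaining multilinear forms and polynomials on preduals of Lorentz sequence spaces}, Studia Math. \textbf{127} (1998), 99--112.

\bibitem{KLM} S.~K. Kim, H.~J. Lee, and M.~Mart\'in, \emph{Bishop--Phelps--Bollob\'as property for bilinear forms on spaces of continuous functions}, Math. Z. \textbf{283} (2016), 157--167.

\bibitem{MMPR} J.~Mart\'inez-Moreno, J.~F. Mena-Jurado, R.~Pay\'a, and A.~Rodr\'iguez-Palacios, \emph{An approach to numerical ranges without Banach algebra theory}, Illinois J. Math. \textbf{29} (1985), 609--626.

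\bibitem{PWPVJ} D.~P\'erez-Garc\'ia, M.~M. Wolf, C.~Palazuelos, I.~Villanueva, and M.~Junge, \emph{Unbounded violation of tripartite Bell inequalities}, Comm. Math. Phys. \textbf{279} (2008), 455--486.

\bibitem{Pis78} G.~Pisier, \emph{Grothendieck's theorem for noncommutative $C^*$-algebras, with an appendix on Grothendieck's constants}, J. Funct. Anal. \textbf{29} (1978), 397--415.

\bibitem{Pis12} G.~Pisier, \emph{Grothendieck's theorem, past and present}, Bull. Amer. Math. Soc. \textbf{49} (2012), 237--323.

\bibitem{Ste} C.~Stegall, \emph{Optimization of functions on certain subsets of Banach spaces}, Math. Ann. \textbf{236} (1978), 171--176.

\bibitem{Sza} A.~Szankowski, \emph{$B(H)$ does not have the approximation property}, Acta Math. \textbf{147} (1981), 89--108.

\bibitem{Tonge} A.~Tonge, \emph{The von Neumann inequality for polynomials in several Hilbert--Schmidt operators}, J. London Math. Soc. (2) \textbf{18} (1978), 519--526.

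\end{thebibliography}

\end{document}
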